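\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma_k}
\newcommand{\bG}{\overline{\Gamma}_k}

\begin{document}

\title[Singular Solutions]{Singular Solutions to the $\sigma_k$-Yamabe Equation with Prescribed Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge2$, we give a necessary and sufficient condition for the complement of a submanifold of positive dimension in a closed manifold to carry a complete conformal metric of constant positive $\sigma_k$-curvature. We also construct solutions singular on Cantor sets, which show that Gonz\'alez's bound $(n-2k)/2$ for the Hausdorff dimension of the singular set is sharp.
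\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with complete solutions of the $\sigma_k$-Yamabe equation
\begin{equation}\label{eq-main}
\sigma_k(\lambda(A_{\tilde g}))=1,\qquad \lambda(A_{\tilde g})\in\G\qquad\text{on }M\setminus\Sigma .
\end{equation}
Here $(M,g)$ is a closed connected Riemannian manifold of dimension $n\ge3$, $\Sigma$ is a closed subset, and $\tilde g$ is conformal to $g$. The vector $\lambda(A_{\tilde g})$ consists of the eigenvalues of the Schouten tensor of $\tilde g$, $\sigma_k$ is the $k$-th elementary symmetric function, and $\G$ is the component of $\{\sigma_k>0\}$ containing $(1,\dots,1)$. A metric with $\lambda(A)\in\G$ is called \emph{admissible}. The equation was introduced by Viaclovsky \cite{V}, and for $k=1$ it is the Yamabe equation.

For $k=1$, the possible smooth singular sets have long been known. Schoen and Yau \cite{SY} proved that $\dim_H\Sigma\le (n-2)/2$ when $M=\Sp^n$. After the constructions of Schoen \cite{S} and of Mazzeo and Smale \cite{MS}, Mazzeo and Pacard \cite{MP} proved that every submanifold of dimension $0<p\le (n-2)/2$ in a manifold of positive scalar curvature is a singular set. See \cite{CM} and \cite{LZ} for recent work on finite sets and on general closed sets.

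Isolated singularities in a flat background are well understood for all $k$. Their asymptotics were found in \cite{CGS} and \cite{KMPS} for $k=1$, and in \cite{CHY} and \cite{HLT} for $k\ge2$. Expansions of every order were obtained in \cite{HLL}, and Han and Li \cite{HL} realized such expansions by local solutions when $k=1$. Solutions of \eqref{eq-main} with finite $\Sigma$ and $k\ge2$ were constructed in \cite{MSe} and \cite{Si}.

Much less is known about larger singular sets when $k\ge2$, and two different critical dimensions appear. Gonz\'alez \cite{Go} proved that complete solutions on $\Sp^n\setminus\Sigma$, with $k<n/2$, satisfy
\begin{equation}\label{eq-Gonzalez}
\dim_H\Sigma\le\frac{n-2k}{2};
\end{equation}
see also \cite{CHaY} and \cite{GLW}. On the other hand, $\Sp^n\setminus\Sp^p$ is conformal to $\mathbb H^{p+1}\times\Sp^{n-p-1}$, whose Schouten eigenvalues are $v_p/2$, where
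$$v_p=(\underbrace{-1,\dots,-1}_{p+1},\underbrace{1,\dots,1}_{n-p-1}).$$
For $k=2$, this product is admissible only if $p<(n-2-\sqrt n)/2$. In that range Espinal and Gonz\'alez \cite{EG}, building on a radial solution studied by Gonz\'alez and Mazzieri, constructed solutions for $k=2$ by gluing to a nondegenerate metric of constant $\sigma_2$-curvature. To our knowledge, this is the closest earlier existence result.

Which submanifolds are singular sets, and is \eqref{eq-Gonzalez} optimal? The main theorem answers the first question.

\begin{theorem}\label{thm-main}
Let $2\le k\le n$, and let $\Sigma\subset M$ be a nonempty smooth closed submanifold of dimension $p$, not necessarily connected, with $1\le p\le n-1$. Then \eqref{eq-main} has a complete solution if and only if
\begin{itemize}
\item[(a)] the conformal class of $g$ contains an admissible metric on $M$, and
\item[(b)] $v_p\in\bG$.
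\end{itemize}
In this case there are infinitely many solutions which satisfy, as $r=\operatorname{dist}(\cdot,\Sigma)\to0$,
\begin{align}
\tilde g&=\tfrac12\sigma_k(v_p)^{1/k}\,(1+O(r^\gamma))\,r^{-2}g&&\text{if }v_p\in\G,\label{eq-asym1}\\
\tilde g&=(c+o(1))\,|\log r|^{-1/k}\,r^{-2}g&&\text{if }v_p\in\partial\G,\label{eq-asym2}
\end{align}
where $\gamma$ and $c$ are positive constants depending only on $n$, $k$, and $p$.
\end{theorem}

Theorem \ref{thm-main} assumes no conformal flatness and no nondegeneracy. It does not require a smooth solution on $M$, and the necessity part uses no curvature bound and no asymptotic hypothesis. For $k=2$, condition (b) reads $p\le(n-2-\sqrt n)/2$. For $p=1$, it reads $k\le(n-\sqrt n)/2$.

One might expect (b) to bound the dimension of every singular set. It does not.

\begin{theorem}\label{thm-Cantor}
Let $2\le k<n/2$ and $d<(n-2k)/2$. There is a Cantor set $\Sigma\subset\Sp^n$ with $\dim_H\Sigma>d$ such that \eqref{eq-main} has a complete solution on $\Sp^n\setminus\Sigma$.
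\end{theorem}

Thus both critical dimensions are sharp, one for submanifolds and the other for general sets. For $n=11$ and $k=2$, no $3$-dimensional submanifold is a singular set, although some Cantor sets of dimension greater than $3.4$ are. In particular, no criterion in terms of Hausdorff measures or Bessel capacities can describe the singular sets in general.

The existence proof starts from a radial solution concentrated in a tube of radius $\e$ about $\Sigma$. Inside the tube, the linearized operator has no maximum principle. At an isolated point, Han and Li \cite{HL}, following Mazzeo and Pacard, deal with this by solving ordinary differential equations for finitely many low modes. We use the same splitting, but our low modes form a space of infinite dimension. At distance $r$ from $\Sigma$, however, only tangential frequencies of size $O(1/r)$ cause difficulty, and for these the Cauchy problem toward $\Sigma$ is well posed.

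Outside the tube, the equation degenerates to $\sigma_k=0$ as $\e\to0$, so we do not linearize there. We solve the nonlinear Dirichlet problem, and the convexity of the set of subsolutions gives a Lipschitz bound for the solution operator which is independent of $\e$. The inner and outer solutions are then matched by Schwarz's alternating method.

Section \ref{sec-radial} treats radial solutions, and Section \ref{sec-linear} the linearized equation. The existence part of Theorem \ref{thm-main} is proved in Section \ref{sec-approx}. Its necessity part and Theorem \ref{thm-Cantor} are proved in Section \ref{sec-sets}.

\section{Radial Solutions}\label{sec-radial}

In this section, we fix notation and find the model solutions on $\R^n\setminus\R^p$.

We say that a symmetric $2$-tensor lies in $\G$ if its eigenvalues with respect to $g$ do. The following facts are standard; see \cite{CNS}. The cone $\G$ is convex and is preserved by adding nonnegative tensors. On $\G$, the function $\sigma_k^{1/k}$ is concave and $\partial\sigma_k/\partial\lambda_i>0$. For $k\ge2$, a tensor in $\G$ has positive trace on every hyperplane.

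\begin{lemma}\label{lem-boundary}
If $\lambda\in\bG$ has no zero entry, then $\partial\sigma_k/\partial\lambda_i>0$ at $\lambda$ for all $i$, and $\G$ coincides with $\{\sigma_k>0\}$ near $\lambda$.
\end{lemma}

\begin{proof}
We may assume $\sigma_k(\lambda)=0$. If $\partial\sigma_k/\partial\lambda_i=0$, then the coefficients of $x^{k-1}$ and $x^k$ in $Q(x)=\prod_{j\ne i}(1+\lambda_jx)$ both vanish. The polynomial $Q$ has degree $n-1$ and only real roots, so a multiple root of $Q^{(k-1)}$ is a root of $Q$. This contradicts $Q(0)=1$. The second assertion follows from the implicit function theorem.
\end{proof}

Write $\tilde g=w^{-2}g$. Then $A_{\tilde g}=w^{-1}\A(w)$, where
$$\A(w)=\nabla^2w-\frac{|\nabla w|^2}{2w}\,g+wA_g .$$
Let $r$ be a smooth positive function on $M\setminus\Sigma$ which equals the distance to $\Sigma$ on a thin tube $\{r<r_0\}$. With $B(w)=r^2w^{-1}\A(w)$, equation \eqref{eq-main} has the two equivalent forms
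\begin{equation}\label{eq-w}
\sigma_k^{1/k}(\A(w))=\frac1w,\qquad\qquad \sigma_k(B(w))=\Big(\frac rw\Big)^{2k},
\end{equation}
together with the condition $\A(w)\in\G$. We call $w$ admissible if this condition holds.

Set $m=n-p-1$. The punctured tube is $(0,r_0)\times Y$, where $Y$ is the unit normal bundle of $\Sigma$, with fiber $\Sp^m$. We equip it with the metric $\bar g=r^{-2}g$. Near a point $x$ of the tube, take Fermi coordinates built from normal coordinates on $\Sigma$ and a radially parallel normal frame, and dilate them by $1/r(x)$. In these coordinates, on the unit $\bar g$-ball about $x$, the metric $\bar g$ is $O(r)$-close in every $C^j$ to the metric $r^{-2}|dx|^2$ of the \emph{flat model} $\R^n\setminus\R^p$. The latter is $\mathbb H^{p+1}\times\Sp^m$.

For a radial function $w=w(r)$, we call $\beta=rw'/w$ its \emph{slope}, and a dot denotes $r\,d/dr$. The tensor $r\nabla^2r$ annihilates $\partial_r$ and differs by $O(r)$ from the projection onto the fibers of $Y$. Hence
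\begin{equation}\label{eq-B}
B(w)=D(\beta,\dot\beta)+\beta\,O(r)+r^2A_g,
\end{equation}
where the tensor $O(r)$ does not depend on $w$, and $D(\beta,\dot\beta)$ is diagonal with entries
$$-\tfrac12\beta^2\ \ (p\text{ times}),\qquad \beta-\tfrac12\beta^2\ \ (m\text{ times}),\qquad \dot\beta-\beta+\tfrac12\beta^2 .$$
These correspond to the directions along $\Sigma$, the fiber directions, and $\partial_r$. Define polynomials $S$ and $H$, and a vector $\nu$, by
$$\sigma_k(D(\beta,s))=S(\beta)s+H(\beta),\qquad D(\beta,0)=\tfrac12\beta\,\nu(\beta).$$
The entries of $\nu(\beta)$ are $-\beta$, $2-\beta$, and $\beta-2$, so $\nu$ is affine and $\nu(1)$ is a permutation of $v_p$.

\emph{From now until the end of Section \ref{sec-approx}, we assume $p\ge1$, $k\ge2$, and $v_p\in\bG$.}

\begin{lemma}\label{lem-algebra}
We have $m\ge2k$, and there is $\beta_*\in[1,2)$ with the following properties.

{\rm(i)} $\nu(\beta)\in\G$ for $0\le\beta<\beta_*$, and $\nu(\beta)\notin\bG$ for $\beta>\beta_*$. In particular, $\beta_*=1$ if and only if $v_p\in\partial\G$.

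{\rm(ii)} For $\beta$ in an open interval containing $(0,\beta_*]$, we have $S(\beta)>0$, and $D(\beta,s)\in\G$ whenever $S(\beta)s+H(\beta)>0$.

{\rm(iii)} $H'(\beta)=-\big(p+(n-2k)(\beta-1)\big)S(\beta)$.
\end{lemma}

\begin{proof}
The vector $\nu(0)/2$ is obtained from $\nu(1)$ by raising $p$ entries from $-1$ to $0$, so it lies in $\G$ by Lemma \ref{lem-boundary}. Thus $\binom mk>\binom m{k-1}$, which gives $m\ge2k$. Since $\nu(2)\notin\bG$, (i) follows by convexity.

For $0<\beta\le\beta_*$, Lemma \ref{lem-boundary} gives $S(\beta)>0$ and $D(\beta,1)\in\G$. Both conditions are open in $\beta$. The set $\{s:Ss+H>0\}$ is connected, and (ii) follows.

For (iii), put $y=\beta-1$, $a=-\beta^2/2$, $b=\beta-\beta^2/2$, and $P=(1+ax)^p(1+bx)^m$. Then $S$ is the coefficient of $x^{k-1}$ in $P$, and $H$ is the coefficient of $x^k$ in $(1-bx)P$. Using $a'=-\beta$, $b'=-y$, and $\beta(a+b)=2ay$, we find
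$$\partial_\beta\big[(1-bx)P\big]=x\big[2y\,x\partial_xP-(p+(n-2)y)P\big].$$
Now compare the coefficients of $x^k$.
\end{proof}

In the flat model, write $w=re^{\xi(t)}$ with $t=\log r$, so that $\beta=1+\dot\xi$, and put $q=e^{-2k\xi}$. Then \eqref{eq-w} becomes
\begin{equation}\label{eq-ODE}
\dot\beta=\Phi(\beta,q):=\frac{q-H(\beta)}{S(\beta)},\qquad \dot q=-2k(\beta-1)q .
\end{equation}
The point $(\beta_*,0)$ is an equilibrium, with eigenvalues $-2k(\beta_*-1)$ and
$$\kappa:=\Phi_\beta(\beta_*,0)=p+(n-2k)(\beta_*-1)\ge1 .$$

\begin{lemma}\label{lem-profile}
{\rm(i)} If $\beta_*>1$, then \eqref{eq-ODE} has a solution on $\R$, with $q>0$, $\inf\beta>0$, and $\beta<\beta_*$, which converges exponentially to $(1,H(1))$ as $t\to-\infty$ and to $(\beta_*,0)$ as $t\to\infty$.

{\rm(ii)} If $\beta_*=1$, then \eqref{eq-ODE} has a solution on $(-\infty,0]$, with $q>0$ and $\beta<1$, such that $\beta\to1$ and $|t|\,q\to pS(1)/(2k)$ as $t\to-\infty$.
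\end{lemma}

\begin{proof}
(i) Take the branch of the stable manifold of the saddle $(\beta_*,0)$ on which $q>0$. Near the saddle it satisfies $\beta<\beta_*$, and this persists backward in time because $\Phi(\beta_*,q)>0$. Put $I(\beta)=\int_1^\beta S$ and
$$E=e^{-(n-2k)\xi}\Big[\frac{n-2k}{n}\,q-H(\beta)-pI(\beta)\Big].$$
By Lemma \ref{lem-algebra}(iii), as long as $\beta>0$,
$$\dot E=(n-2k)\,p\,(\beta-1)I(\beta)\,e^{-(n-2k)\xi}\ge0,$$
with equality only where $\beta=1$. Since $E\to0$ as $t\to\infty$, we have $E<0$, that is, $0<\frac{n-2k}nq<H+pI$. Hence $q$ is bounded. Also $\beta$ stays away from $0$, because $H(0)+pI(0)<0$. So the solution exists for all $t$.

For $t\le0$, the inequality $E\le E(0)<0$ bounds $q$ from below. By LaSalle's principle, the solution tends to $(1,H(1))$ as $t\to-\infty$. The eigenvalues at this point are the roots of
\begin{equation}\label{eq-roots}
x^2-px+2kH(1)/S(1)=0 .
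\end{equation}
They have positive real parts, so the convergence is exponential.

(ii) On a center manifold at $(1,0)$ we have $\beta=1-q/(pS(1))+O(q^2)$. Therefore $\dot q=2kq^2/(pS(1))+O(q^3)$, and the branch $q>0$ has the stated behavior.
\end{proof}

\section{Linearized $\sigma_k$-Yamabe Equations}\label{sec-linear}

In this section, we assume $\beta_*>1$ and construct a right inverse of the linearized operator in a thin tube, with bounds independent of the size of the tube.

Let $\xi,\beta,q$ be given by Lemma \ref{lem-profile}(i). For small $\e>0$, set
$$t=\log(r/\e),\qquad w_\e=re^{\xi(t)} .$$
An admissible function $e^\varphi w_\e$ solves \eqref{eq-w} if and only if $\N(\varphi)=0$, where
$$\N(\varphi)=S(\beta)^{-1}\big[\sigma_k(B(e^\varphi w_\e))-qe^{-2k\varphi}\big].$$
Let $\Delta_v$ be the Laplacian of the fibers of $Y$, and $\Delta_h$ the horizontal Laplacian of the normal connection. In the flat model, $\N(0)=0$ and the linearization of $\N$ at $0$ is
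$$L=\partial_t^2+b_1\partial_t+b_2\Delta_v+b_3r^2\Delta_h+b_0 .$$
The coefficients depend only on $t$. We have $b_1=-\Phi_\beta(\beta,q)$ and $b_0=2kq/S(\beta)$, while $b_2$ and $b_3$ are ratios of partial derivatives of $\sigma_k$ at $D(\beta,\dot\beta)$. By Lemma \ref{lem-boundary}, $b_2$ and $b_3$ lie between positive constants on $\R$. The pair $(b_1,b_0)$ converges exponentially to $(-p,2kH(1)/S(1))$ as $t\to-\infty$, and to $(-\kappa,0)$ as $t\to\infty$.

We use the same operator $L$ on the tube about $\Sigma$. In the coordinates of Section \ref{sec-radial}, $\N(0)$ and the coefficients of $\N'(0)-L$ are $O(r)$ in every $C^j$.

Fix $\alpha\in(0,1)$ and $0<\gamma<\gamma_0<1$, with $\gamma_0$ smaller than the real parts of the roots of \eqref{eq-roots}. Since $\gamma<\kappa$, there are $t_1\in\R$, $c>0$, and a smooth function $\chi(t)\ge0$, constant for $t\le t_1-1$ and zero for $t\ge t_1$, such that
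\begin{equation}\label{eq-chi}
(L-\chi)e^{at}\le-ce^{at}\quad\text{on }\R,\qquad\text{for }a=\gamma\text{ and }a=\gamma/2 .
\end{equation}
Let $T\ge t_1+2$ and $\e e^{T+2}\le r_0$. On $\mathcal C_T=(-\infty,T]\times Y$, we use the weighted H\"older norms
$$\|\varphi\|_j=\sup_{x\in\mathcal C_T}e^{\gamma(T-t(x))}\|\varphi\|_{C^{j,\alpha}(B_1(x)\cap\mathcal C_T)} .$$
Balls and H\"older norms, including those on slices $\{t=\mathrm{const}\}$, refer to $\bar g$.

We need the following standard kernel estimate; see \cite[Section 3]{KP}.

\begin{lemma}\label{lem-kernel}
Let $\Sigma$ be a closed connected $p$-dimensional Riemannian manifold. There are constants $J$ and $C$ such that, for $0<h\le1$ and $\mu\in C^\infty([0,\infty))$ supported in $[0,2]$, the kernel of $\mu(-h^2\Delta_\Sigma)$ is bounded by
$C\|\mu\|_{C^J}\,h^{-p}\big(1+d(x,x')/h\big)^{-p-2}.$
\end{lemma}

\begin{theorem}\label{thm-linear}
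There is a linear map $(f,b)\mapsto\varphi$ such that $L\varphi=f$ in $\mathcal C_T$, $\varphi=b$ on $\{t=T\}$, and
$$\|\varphi\|_2\le C\big(\|f\|_0+\|b\|_{C^{2,\alpha}}\big),$$
where $C$ is independent of $T$ and $\e$.
\end{theorem}

\begin{proof}
We may assume that $\Sigma$ is connected and, after subtracting an extension of $b$, that $b=0$.

{\it Step 1.} We invert $L-\chi$. Let $X$ be the space of continuous functions on $\mathcal C_T$ with finite norm $\|f\|_X=\sup e^{\gamma(T-t)}|f|$. By exhaustion and \eqref{eq-chi}, for each $f\in X$ there is a unique $Gf\in X$, locally in $W^{2,s}$ for all $s<\infty$, such that $(L-\chi)Gf=f$ and $Gf=0$ on $\{t=T\}$. Here $e^{\gamma t}$ is the barrier for existence, and $e^{\gamma t/2}$ the barrier for uniqueness. Local elliptic estimates give
\begin{equation}\label{eq-G}
\|Gf\|_X+\big\||\nabla Gf|_{\bar g}\big\|_X\le C\|f\|_X,\qquad \|Gf\|_2\le C\|f\|_0 .
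\end{equation}
Parallel transport acts isometrically on the fibers, so $L$ commutes with averaging over the fibers. We may therefore treat separately functions of mean zero and functions constant on the fibers.

{\it Step 2.} We consider functions of mean zero on each fiber. Set
$$L_1=\partial_t^2+b_1\partial_t-mb_2+b_3r^2\Delta_\Sigma+b_0 .$$
Differentiating normal translations of the radial solution in the flat model gives $L_1(\beta e^{-t})=0$. Hence, for $\psi=\psi(t)$,
$$L_1(\beta e^{-t}\psi)=\beta e^{-t}(\ddot\psi-\tilde b\dot\psi),\qquad \tilde b=2-b_1-2\dot\beta/\beta .$$
The limits $p+2$ and $\kappa+2$ of $\tilde b$ exceed $2$. Therefore, for $0<a<1$, the function
$$\Theta_a(t)=\beta e^{-t}\int_{-\infty}^t\int_{t'}^\infty\exp\Big((1+a)s-\int_{t'}^s\tilde b\Big)ds\,dt'$$
is comparable to $e^{at}$ on $\R$ and satisfies $L_1\Theta_a=-\beta e^{at}$.

Let $\varphi$ have mean zero, $\|\varphi\|_2<\infty$, $\varphi=0$ on $\{t=T\}$, and $(L-\theta\chi)\varphi=f$ with $\theta\in[0,1]$. Let $\rho$ be the $L^2$ norm of $\varphi$ on the fibers, a function on $(-\infty,T]\times\Sigma$. The first nonzero eigenvalue of $\Sp^m$ is $m$, so the Cauchy--Schwarz inequality gives
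$$L_1\rho\ge-Ce^{\gamma(t-T)}\|f\|_0\quad\text{where }\rho>0 .$$
For a large constant $C'$, the quotient $(\rho-C'e^{-\gamma T}\|f\|_0\Theta_\gamma)/\Theta_{\gamma/2}$ therefore has no positive interior maximum. It is nonpositive at $t=T$ and tends to $0$ as $t\to-\infty$. Thus $\rho\le Ce^{\gamma(t-T)}\|f\|_0$, and local Schauder estimates give $\|\varphi\|_2\le C\|f\|_0$, uniformly in $\theta$. By Step 1 and the method of continuity, $L$ is invertible on functions of mean zero, with this bound.

{\it Step 3.} We consider functions on $(-\infty,T]\times\Sigma$, and first remove the high frequencies. Fix a smooth $\eta$ supported in $[0,2]$ with $\eta(0)=1$. For $K\ge1$, let $P$ act on each slice by $\eta(-K^{-2}r^2\Delta_\Sigma)$. Since $P1=1$, Lemma \ref{lem-kernel} gives
$$|(1-P)\varphi|\le CK^{-1}\sup_\Sigma r|\nabla_\Sigma\varphi|$$
on each slice. By \eqref{eq-G}, we can fix $K$, independent of $T$ and $\e$, so that $\chi(1-P)G$ has norm at most $1/2$ on the functions in $X$ that are constant on the fibers. Put
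$$\varphi_1=G\big(1+\chi(1-P)G\big)^{-1}f .$$
Then $\|\varphi_1\|_X\le C\|f\|_X$ and $L\varphi_1=f+\chi P\varphi_1$.

{\it Step 4.} We remove $\chi P\varphi_1$ by integrating toward $\Sigma$. For $t\le s\le t_1$ and $0\le\lambda\le2K^2$, let $y(t,s,\lambda)$ solve
$$\ddot y+b_1\dot y+\big(b_0-b_3\lambda e^{2(t-s)}\big)y=0,\qquad y|_{t=s}=0,\quad\dot y|_{t=s}=-1 .$$
The coefficients differ from those of \eqref{eq-roots} by functions which are uniformly bounded in $L^1(-\infty,s)$. Gronwall's inequality, applied to this equation and its derivatives in $\lambda$, gives
$|\partial_\lambda^jy|\le C_je^{\gamma_0(t-s)}$ for all $j$. Set $\varphi_2=0$ for $t\ge t_1$, and
$$\varphi_2(t)=\int_t^{t_1}\chi(s)\,y\big(t,s,-\e^2e^{2s}\Delta_\Sigma\big)(P\varphi_1)(s)\,ds\qquad\text{for }t\le t_1 .$$
On bounded intervals of $t$, only finitely many eigenfunctions of $\Delta_\Sigma$ occur. Duhamel's formula for each of them gives $L\varphi_2=\chi P\varphi_1$. By Lemma \ref{lem-kernel},
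$$|\varphi_2(t)|\le C\|f\|_X\int_t^{t_1}e^{\gamma_0(t-s)}e^{\gamma(s-T)}ds\le Ce^{\gamma(t-T)}\|f\|_X .$$
Hence $\varphi=\varphi_1-\varphi_2$ solves $L\varphi=f$, vanishes at $t=T$, and satisfies $\|\varphi\|_X\le C\|f\|_X$. Schauder estimates complete the proof.
\end{proof}

\section{Approximate Solutions}\label{sec-approx}

In this section, we prove the existence part of Theorem \ref{thm-main}. By (a), we may assume that $g$ is admissible. A conformal change of $g$ multiplies $r^{-2}g$ by $1+O(r)$, so it does not affect \eqref{eq-asym1} and \eqref{eq-asym2}.

A \emph{subsolution} is an admissible $w$ with $\sigma_k^{1/k}(\A(w))\ge1/w$, and it is \emph{strict} if the inequality is strict. A \emph{supersolution} is a positive $C^2$ function which is a strict subsolution at no point. We use two known results.

\begin{theorem}[B. Guan \cite{Gu}; see also {\cite[Section 4]{LN}}]\label{thm-Dirichlet}
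Let $\underline w$ be a smooth subsolution on a compact connected manifold with nonempty smooth boundary. Then \eqref{eq-w} has a smooth admissible solution $w\ge\underline w$ with $w=\underline w$ on the boundary.
\end{theorem}

\begin{theorem}[P. Guan and G. Wang \cite{GW1}]\label{thm-local}
For a smooth admissible solution of \eqref{eq-w} in a ball, the first and second derivatives of $\log w$ on a smaller ball are bounded in terms of the background geometry and a positive lower bound for $w$.
\end{theorem}

If $w$ is also bounded above, all higher derivatives are then bounded by the Evans--Krylov and Schauder estimates \cite{GT}.

The next lemma replaces the maximum principle. It rests on the familiar concavity of $\A$.

\begin{lemma}\label{lem-comparison}
Let $\Omega\Subset M\setminus\Sigma$ be open. Let $z$ be a strict subsolution, $w$ a subsolution, and $v$ a supersolution in $\Omega$, all continuous on $\overline\Omega$, where $v$ may be $+\infty$ on $\partial\Omega$. If $z<v$ on $\overline\Omega$ and $w\le v$ on $\partial\Omega$, then $w\le v$ in $\Omega$.
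\end{lemma}

\begin{proof}
Let $w_\theta=\theta w+(1-\theta)z$ for $0\le\theta<1$. Since $|\nabla w|^2/w$ is convex in $w$, we have $\A(w_\theta)\ge\theta\A(w)+(1-\theta)\A(z)$. Since $\sigma_k^{1/k}$ is concave and $1/w$ is convex, $w_\theta$ is a strict subsolution. Moreover, $w_\theta<v$ on $\partial\Omega$. If the conclusion fails, some $w_\theta$ touches $v$ from below at an interior point. At that point $\A(v)\ge\A(w_\theta)$, so $v$ is a strict subsolution there, a contradiction.
\end{proof}

We next show how to continue radial barriers away from $\Sigma$.

\begin{lemma}\label{lem-continue}
Let $\beta_1\in(0,3)$ with $\beta_1\ne\beta_*$, and let $r_1>0$ be small, depending on $\beta_1$. Let $w$ be a smooth radial function on $\{r_1/2\le r\le r_1\}$ whose slope satisfies $|\beta-\beta_1|+|\dot\beta|\le\eta$.

{\rm(i)} Let $\beta_1<\beta_*$. If $\eta=\eta(\beta_1,r_1)$ is small and $w\ge1/\eta$, there is a smooth $z$ on $\{r\ge r_1/2\}$, equal to $w$ near $r=r_1/2$, such that $\sigma_k(B(z))\ge2(r/z)^{2k}$. Moreover, $B(z)$ lies in a compact subset of $\G$ and $|\nabla\log z|$ is bounded, both independently of $w$.

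{\rm(ii)} Let $\beta_1>\beta_*$. If $\eta=\eta(\beta_1)$ is small, then $w$ extends to a radial supersolution on $\{r_1/2\le r<r_2\}$, with $r_2\le C(\beta_1)r_1$, which has slope greater than $\beta_*$ and tends to $+\infty$ as $r\to r_2$.
\end{lemma}

\begin{proof}
(i) We first find an admissible $z_0$ on $M\setminus\Sigma$ with slope $\beta_1$ near $\Sigma$. The set $\nu([0,\beta_1])$ is compact in $\G$, and $A_g\in\G$. So by \eqref{eq-B} there are $c,r'>0$ such that a radial function is admissible wherever
$$r\le r',\qquad 0<\beta\le\beta_1,\qquad|\dot\beta|\le c\beta .$$
Choose a positive nonincreasing function $\omega$ with $\omega=1$ on $(-\infty,0]$, $\omega(\infty)=0$, and $|\omega'|\le c\omega$. Let the slope of $z_0$ be $\beta_1\omega(\log(r/r''))$, multiplied by a fixed cutoff which is $1$ for $r\le r'/2$ and $0$ for $r\ge r'$. Extend $z_0$ by a constant outside the tube. If $r''$ is small, then $\beta$ and $\dot\beta$ are so small on $\{r\ge r'/2\}$ that $z_0$ is admissible there too.

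Let $r_1\le r''$, and choose a constant $\Lambda$ with $\Lambda z_0=w$ at $r=r_1$. Then $\log(w/\Lambda z_0)$ is $O(\eta)$ in $C^2$, and $\Lambda$ is large when $\eta$ is small. Interpolating between $\log w$ and $\log(\Lambda z_0)$ with a cutoff gives $z$.

(ii) The matrices $D(\beta,0)$ with $(\beta_*+\beta_1)/2\le\beta\le4$ are at positive distance from $\bG$. Continue $\beta$ so that it rises slowly to $4$. By \eqref{eq-B}, $w$ is nowhere admissible in this range. Afterwards keep $\beta\ge3$, and let $\int\beta\,dr/r$ diverge at a finite radius. There the trace of $B(w)$ on $\partial_r^\perp$ is at most $(n-1)(\beta-\beta^2/2)+C\beta r<0$, so again $w$ is not admissible.
\end{proof}

In the borderline case, these barriers are enough.

\begin{proof}[Proof of existence when $v_p\in\partial\G$]
Let $\xi,\beta,q$ be the solution in Lemma \ref{lem-profile}(ii), evaluated at $t-\tau$, where $t=\log(r/\e)$. As $\tau\to\infty$, $(\beta,\dot\beta,q)\to(1,0,0)$ uniformly for $t$ bounded above. Set
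$$\zeta=2\delta\log(1+e^{t/2}),\qquad\omega=\dot\zeta=\frac{\delta\sqrt r}{\sqrt\e+\sqrt r},\qquad w_\pm=re^{\xi\pm\zeta} .$$
Note that $0<\dot\omega\le\omega/2$ and $\omega\ge\delta\sqrt r/2$. We choose $\delta$, $r_1$, $\e$ small, and then $\tau$ large, in this order.

Near $(1,0)$ we have $\Phi_\beta\ge3/4$. On $\{r\le r_1\}$, the ratio $\zeta/\omega$ is bounded independently of $\tau$. Hence, on this set,
$$\mp\big[\dot\beta\pm\dot\omega-\Phi(\beta\pm\omega,qe^{\mp2k\zeta})\big]\ge\omega/5 .$$
For small $r_1$, the right side dominates the error $O(r)$ in \eqref{eq-B}. By Lemma \ref{lem-boundary}, $w_-$ is a strict subsolution and $w_+$ is a supersolution on $\{0<r\le r_1\}$.

Since $(\omega,\dot\omega)\to(\delta,0)$ as $t\to\infty$, Lemma \ref{lem-continue}(i) with $\beta_1=1-\delta$ continues $w_-$ to a strict subsolution $z$ on $M\setminus\Sigma$. Lemma \ref{lem-continue}(ii) with $\beta_1=1+\delta$, applied at a large fixed value of $t$, continues $w_+$ to a supersolution $v$ on $\{0<r<r_2\}$ which blows up at $r_2<r_1/2$. Comparing slopes, we see that $z<v$.

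Theorem \ref{thm-Dirichlet} gives solutions $w_j\ge z$ on $\{r\ge1/j\}$ with $w_j=z$ on the boundary. By Lemma \ref{lem-comparison}, $w_j\le v$ for $1/j\le r<r_2$. As $M\setminus\Sigma$ is connected, Theorem \ref{thm-local} yields a subsequence converging to a solution $w$ on $M\setminus\Sigma$, with $w\ge z$ everywhere and $w_-\le w\le w_+$ near $\Sigma$. This proves \eqref{eq-asym2}, which implies completeness. Since $z\to\infty$ on compact sets as $\tau\to\infty$, there are infinitely many solutions.
\end{proof}

For the rest of this section, let $\beta_*>1$, and use the notation of Section \ref{sec-linear}. We first solve the outer problem.

\begin{prop}\label{prop-outer}
There are constants $t_0$, $c_0$, $c_1$, $C>0$ and, for all small $\e$, a strict subsolution $z$ on $\Omega_\e=\{r\ge\e e^{t_0}\}$ with the following properties. For each smooth $\psi$ on $\partial\Omega_\e$ with $\|\psi\|_{C^2}\le c_1$, there is a unique solution $W_\psi>z$ of \eqref{eq-w} on $\Omega_\e$ with boundary value $e^\psi w_\e$, and
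\begin{equation}\label{eq-Lip}
\sup_{\Omega_\e}\big|\log(W_\psi/W_{\psi'})\big|\le C\sup|\psi-\psi'| .
\end{equation}
For each fixed $T$, on $\{t_0\le t\le T+1\}$, we have $z\le e^{-2c_0}w_\e$ for small $\e$, and $W_0/w_\e\to1$ uniformly as $\e\to0$.
\end{prop}

\begin{proof}
Consider the functions $w_\e e^{\delta(t-t_0)}$, which have slope $\beta+\delta$. We have
$$\frac{\partial}{\partial\delta}\Phi\big(\beta+\delta,qe^{-2k\delta(t-t_0)}\big)=\Phi_\beta-\frac{2k(t-t_0)\,qe^{-2k\delta(t-t_0)}}{S(\beta+\delta)} .$$
Since $(\beta,q)\to(\beta_*,0)$ exponentially, we can fix $t_0$ large and $\delta_0\in(0,\beta_*-1)$ small so that this is at least $\kappa/2$ for $t\ge t_0$ and $|\delta|\le\delta_0$. Consequently, for $0<\delta\le\delta_0$ and $t\ge t_0$,
\begin{equation}\label{eq-margin}
\mp\big[\dot\beta-\Phi\big(\beta\pm\delta,qe^{\mp2k\delta(t-t_0)}\big)\big]\ge\kappa\delta/2 .
\end{equation}

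By \eqref{eq-margin} and \eqref{eq-B}, $w_\e e^{-\delta(t-t_0)}$ is a strict subsolution for $\e e^{t_0}\le r\le r_1$, with $r_1=r_1(\delta)$ independent of $\e$. On $\{r_1/2\le r\le r_1\}$, as $\e\to0$, its slope tends to $\beta_*-\delta$ in $C^1$, and its size is of order $\e^{1-\beta_*+\delta}\to\infty$. So Lemma \ref{lem-continue}(i) continues it to a strict subsolution $z^\delta$ on $\Omega_\e$.

Likewise, for fixed $T$ and small $\e$, Lemma \ref{lem-continue}(ii) gives a supersolution $v^\delta\ge w_\e$ which equals $w_\e e^{\delta(t-t_0)}$ for $t_0\le t\le T+1$ and blows up at a value of $t$ bounded independently of $\e$.

Uniformly in $\e$, the tensor $B(z^{\delta_0})$ lies in a compact subset of $\G$, the quantity $r|\nabla\log z^{\delta_0}|$ is bounded, and $\sigma_k(B(z^{\delta_0}))-(r/z^{\delta_0})^{2k}$ has a positive lower bound. Hence there is $c_0>0$ such that $e^uz^{\delta_0}$ is a strict subsolution whenever
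$$|u|+r|\nabla u|+r^2|\nabla^2u|\le2c_0 .$$
Put $z=e^{-2c_0}z^{\delta_0}$. If $c_1$ is small, $\psi$ has an extension $u$ of this kind with $|u|\le c_0$. Theorem \ref{thm-Dirichlet} then gives a solution $W_\psi\ge e^{c_0}z$. It is unique by Lemma \ref{lem-comparison}.

Let $s=\sup|\psi-\psi'|$ and $\theta=s/(1-e^{-c_0})$, so that $\theta\le1/2$ for small $c_1$. On $\partial\Omega_\e$, the subsolution $(1-\theta)W_\psi+\theta z$ is at most $(1-s)W_\psi\le W_{\psi'}$. Lemma \ref{lem-comparison} gives $(1-\theta)W_\psi\le W_{\psi'}$ in $\Omega_\e$, and \eqref{eq-Lip} follows by symmetry.

Finally, the same lemma gives $z^\delta\le W_0\le v^\delta$ on $\{t_0\le t\le T+1\}$, for each fixed $\delta$ and all small $\e$. Hence $W_0/w_\e\to1$ there.
\end{proof}

\begin{proof}[Proof of existence when $v_p\in\G$]
We choose $T\ge\max\{t_0,t_1\}+2$ large, then $\vartheta>0$ small, and then $\e$ small. The constants $C$ are independent of all three.

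{\it Step 1.} We solve the inner problem. Write $\N(\varphi)=\N(0)+L\varphi+R(\varphi)$. Since $r\le\e e^Te^{\gamma(t-T)}$ on $\mathcal C_T$, we have $\|\N(0)\|_0\le C\e e^T$. For $\|\varphi\|_2,\|\varphi'\|_2\le1$, we also have
$$\|R(\varphi)-R(\varphi')\|_0\le C\big(\e e^T+\|\varphi\|_2+\|\varphi'\|_2\big)\|\varphi-\varphi'\|_2 .$$
Let $\mathcal B$ be the closed ball of radius $\vartheta$ in $C^{2,\alpha}(\{t=T\})$, and let $\e e^T\le\vartheta$. By Theorem \ref{thm-linear} and the contraction mapping principle, for each $b\in\mathcal B$ there is $\varphi_b$, depending continuously on $b$, such that
$$\N(\varphi_b)=0\ \text{ in }\mathcal C_T,\qquad\varphi_b|_{t=T}=b,\qquad\|\varphi_b\|_2\le C\vartheta .$$
For $t\le T$, the matrices $D(\beta,\dot\beta)$ lie in a compact subset of $\G$. So for small $\vartheta$, the function $e^{\varphi_b}w_\e$ is an admissible solution, smooth for $t<T$. The restriction $\psi_b=\varphi_b|_{t=t_0}$ satisfies
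$$\|\psi_b\|_{C^2}\le C\vartheta e^{-\gamma T}\le c_1 .$$

{\it Step 2.} We estimate the corresponding outer solution. Set $u_b=\log(W_{\psi_b}/w_\e)$. By Proposition \ref{prop-outer},
\begin{equation}\label{eq-ub}
\N(u_b)=0,\qquad|u_b|\le C\vartheta e^{-\gamma T}+o(1)\qquad\text{for }|t-T|\le1,
\end{equation}
where $o(1)\to0$ as $\e\to0$, uniformly in $b$.

Theorem \ref{thm-local}, with background metric $\bar g$, bounds all derivatives of $u_b$ on $\{|t-T|\le1/2\}$ by constants depending on $T$ but not on $\vartheta$ or $\e$. By interpolation, $u_b$ is as small as we wish in $C^4$ there, once $\vartheta$ and $\e$ are small. Thus $\N(u_b)-\N(0)=-\N(0)$ is a linear equation for $u_b$ whose coefficients are $C^2$-close to those of $L$. The Schauder estimates for this equation are independent of $T$, and \eqref{eq-ub} gives
\begin{equation}\label{eq-Psi}
\|u_b|_{t=T}\|_{C^{3}}\le C\vartheta e^{-\gamma T}+o(1).
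\end{equation}

{\it Step 3.} We match the two solutions. Define $\Psi(b)=u_b|_{t=T}$. If $T$ is large and $\e$ is small, \eqref{eq-Psi} shows that $\Psi$ maps $\mathcal B$ into a compact subset of $\mathcal B$. It is continuous by \eqref{eq-Lip} and interpolation. By Schauder's theorem, it has a fixed point $b$.

The solutions $e^{\varphi_b}w_\e$ and $W_{\psi_b}$ agree at $t=t_0$ and at $t=T$. Both exceed $z$ between these slices, because $|\varphi_b|\le C\vartheta<2c_0$. By Lemma \ref{lem-comparison}, they coincide there, and so define a smooth solution $w$ on $M\setminus\Sigma$.

As $r\to0$, we have $(r/w)^{2k}=H(1)(1+O(r^\gamma))$, and $H(1)=2^{-k}\sigma_k(v_p)$. This proves \eqref{eq-asym1}, and hence completeness. Since $z\to\infty$ on compact sets as $\e\to0$, there are infinitely many solutions.
\end{proof}

\section{Singular Sets}\label{sec-sets}

In this section, we prove that (a) and (b) are necessary, and then construct the Cantor sets. We no longer assume that $g$ is admissible or that $v_p\in\bG$.

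\begin{prop}\label{prop-b}
Let $1\le p\le n-1$. If $w^{-2}g$ is complete on $M\setminus\Sigma$ and $\A(w)\in\bG$, then $v_p\in\bG$.
\end{prop}

\begin{proof}
Suppose $v_p\notin\bG$. We construct a divergent curve of finite length.

{\it Step 1.} We derive a linear inequality. Separate $v_p$ from $\bG$ by a linear functional, and average it over the permutations fixing $v_p$. After adding a small multiple of $\sigma_1$, we obtain $a,a'>0$ such that
$$a\sum_{i\le p+1}\lambda_i+a'\sum_{i>p+1}\lambda_i\ge0\ \text{ on }\bG,\qquad a'm<a(p+1).$$
Functionals of this form occur in the Bochner argument of \cite{GLW}.

Work on the tube with the metric $\bar g$. Let $Q$ be the endomorphism equal to $a'$ on the fiber directions and to $a$ on their orthogonal complement, and put $\Delta_Q=\operatorname{tr}(Q\nabla^2)$. Since $p\ge1$ and $a'm<a(p+1)$, we have $Q\le\frac12\operatorname{tr}Q$.

Write $w^{-2}g=e^{-2\phi}\bar g$. By convexity and symmetry, the diagonal of a matrix in $\bG$ is a vector in $\bG$. Therefore
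$$0\le\Delta_Q\phi+\langle Q\nabla\phi,\nabla\phi\rangle-\tfrac12(\operatorname{tr}Q)|\nabla\phi|^2+\tfrac12\big(a'm-a(p+1)\big)+O(r).$$
After shrinking $r_0$, we obtain $\Delta_Q\phi\ge2c>0$ on $\{0<r\le r_0\}$. We may also assume
$$\Delta_Qr^{1/2}=\big(a(\tfrac14-\tfrac p2)+O(r)\big)r^{1/2}<0 .$$

{\it Step 2.} We find a chain of points along which $\phi$ grows linearly. Put $\psi=\phi-\eta\log r$. For small $\eta>0$, we have $\Delta_Q\psi\ge c$.

The function $\psi$ is unbounded above. Otherwise $\phi\to-\infty$ uniformly at $\Sigma$, and the maximum principle gives $\phi+K(r_0^{1/2}-r^{1/2})\le\max_{r=r_0}\phi$ for all $K>0$, which is impossible.

Fix a small $\rho>0$ such that the balls of radius $10\rho$ lie in uniform coordinate charts. Apply the maximum principle to $\psi$ minus a small multiple of $d(x,\cdot)^2$. This gives
$$\max_{\partial B_\rho(x)}\psi\ge\psi(x)+c'\qquad\text{if }r(x)\le r_0/4,$$
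with $c'>0$ independent of $\eta$. Fix $\eta$ with $\eta\rho\le c'/2$. Choose $x_0$ at which $\psi$ exceeds its maximum on $\{r_0/4\le r\le r_0\}$. Inductively, we obtain points $x_j$ with $r(x_j)<r_0/4$, $d(x_j,x_{j+1})=\rho$, and $\psi(x_j)\ge\psi(x_0)+c'j$. Since $|\nabla\log r|=1$,
$$\phi(x_j)\ge\phi(x_0)+c'j/2 .$$
In particular, $r(x_j)\to0$.

{\it Step 3.} We join these points by a short curve. The scalar curvature of $e^{-2\phi}\bar g$ is nonnegative, so $e^{-(n-2)\phi/2}$ is a positive supersolution of the conformal Laplacian of $\bar g$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives
$$\int_{B_{5\rho}(x_j)}e^{-\phi}\le Ce^{-\phi(x_j)} .$$
Choose points $y_j\in B_\rho(x_j)$ independently and uniformly, and join $y_j$ to $y_{j+1}$ by a segment in the chart about $x_j$. The expected length of this segment in the metric $e^{-2\phi}\bar g$ is at most $C\int_{B_{5\rho}(x_j)}e^{-\phi}$. These bounds are summable. So some choice gives a divergent curve of finite length, contrary to completeness.
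\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thm-main}]
Let $w^{-2}g$ be a complete solution. Proposition \ref{prop-b} gives (b), and then $m\ge2k$ by Lemma \ref{lem-algebra}.

We claim that $w\to0$ at $\Sigma$. The function $w^{-(n-2)/2}$ is a positive supersolution of the conformal Laplacian of $g$. Since $\Sigma$ has codimension at least $2$, it extends as a supersolution across $\Sigma$. Suppose $\limsup_{x\to x_0}w(x)>0$ for some $x_0\in\Sigma$. By the weak Harnack inequality, the averages of $1/w$ over small $g$-balls centered at $x_0$ are bounded. Hence $w^{-1}d(\cdot,x_0)^{1-n}$ is integrable near $x_0$. Almost every short geodesic from $x_0$ then leaves $\Sigma$ and has finite length in $w^{-2}g$. This contradiction proves the claim.

Let $w_1=ce^{Kr^2}$ on the tube. Along $\Sigma$, we have $\A(w_1)=c(2K\Pi+A_g)$, where $\Pi$ is the normal projection. As $\Pi\in\G$, we can choose $K$ large and $r_1$ small so that $w_1$ is admissible for $r\le r_1$. Choose $c>0$ so that $4w_1\le w$ on $\{r=r_1\}$. By the claim, $4w\le w_1$ near $\Sigma$.

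Let $F$ be a smooth regularized maximum on $(0,\infty)^2$. We take it convex, nondecreasing, homogeneous of degree one, and equal to the maximum when the ratio of its arguments is outside $(1/2,2)$. Euler's identity and convexity give
$$\A(F(w,w_1))\ge F_1\A(w)+F_2\A(w_1)\in\G .$$
Thus $F(w,w_1)$, extended by $w$ outside $\{r\le r_1\}$, is smooth, positive, and admissible on $M$. This proves (a).
\end{proof}

The last proof uses the theorem of Guan--Wang \cite{GW2} and Li--Li \cite{LL}: for $k<n/2$, every closed locally conformally flat manifold with an admissible metric has a conformal admissible metric with $\sigma_k=1$. The necks below are those of the connected sum construction in \cite{GLW}. The point is to count how many of them fit on a sphere.

\begin{proof}[Proof of Theorem \ref{thm-Cantor}]
Consider a radial metric $w^{-2}|dx|^2$ on $\R^n\setminus\{0\}$ with slope $\beta\in(0,2)$, and set $\zeta=\log\frac{\beta}{2-\beta}$. Then
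$$B(w)=\big(\beta-\tfrac12\beta^2\big)\operatorname{diag}(1,\dots,1,\dot\zeta-1).$$
So the metric is admissible if and only if $\dot\zeta>-(n-2k)/k$. The round metric has $\zeta=2\log r$, and a cylinder has $\zeta=0$. For small $\delta$, put
$$\rho=e^{-2}\delta^{n/(n-2k)} .$$
The interval $[\log\rho+1,\log\delta]$ has length $1+\frac{2k}{n-2k}|\log\delta|$. Hence there is an admissible radial metric which is round for $r\ge\delta$ and cylindrical for $r\le e\rho$.

Choose $N\ge c\delta^{-n}$ points of $\Sp^n$ at mutual distance at least $10\delta$, and make this modification in stereographic coordinates centered at each of them. Let $B_1,\dots,B_N$ be the corresponding balls $\{r<\rho\}$, and let $\iota_i$ be the inversion in $\partial B_i$. Near $\partial B_i$, the new metric is invariant under $\iota_i$. It therefore defines a smooth admissible metric on the double $M'$ of $\Sp^n\setminus\bigcup B_i$.

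Let $\Sigma$ be the limit set of the group generated by the $\iota_i$. It is a Cantor set, and $M'$ is the quotient of $\Sp^n\setminus\Sigma$ by the orientation-preserving subgroup. The theorem quoted above gives a solution on $M'$. Its lift is a complete solution on $\Sp^n\setminus\Sigma$.

It remains to estimate the dimension. The points of $\Sigma$ correspond to infinite words $i_1i_2\cdots$ with $i_j\ne i_{j+1}$. Give these words the uniform probability measure. In the chordal distance, $|\iota_ix-\iota_iy|\ge c\rho^2|x-y|$ for all $x,y\in\Sp^n$. So two points whose words first differ in position $\ell+1$ are at distance at least $\delta(c\rho^2)^\ell$. A set of smaller diameter therefore has measure at most $(N-1)^{-\ell}$. By the mass distribution principle,
$$\dim_H\Sigma\ge\frac{\log(N-1)}{\log(1/(c\rho^2))}\ge\frac{n|\log\delta|-C}{\frac{2n}{n-2k}|\log\delta|+C} .$$
The right side tends to $(n-2k)/2$ as $\delta\to0$.
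\end{proof}

\end{document}
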